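\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}
\usepackage{geometry}
\newcommand{\hh}{\hat h}
\newcommand{\LL}{\mathcal L}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\stmt}[2]{\begin{equation}\label{#1}\parbox{0.86\textwidth}{\itshape #2}\end{equation}}
\title{\MakeUppercase{On Lehmer's Problem for Abelian Varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textit{Mello} has recently shown (arXiv:2611.32749) that Lehmer's conjecture holds, up to an arbitrarily small loss in the exponent, on every elliptic curve with a supersingular prime. This leads one to ask what can be gained on an abelian variety about which nothing is assumed. Let $A$ be an abelian variety of dimension $g$ over a number field $k$, let $\hh$ be the N\'eron--Tate height of a symmetric ample line bundle $\LL$, and let $P\in A(\Qb)$ be a point of infinite order and of degree $D=[k(P):k]$. The best lower bound for $\hh(P)$ that is valid for all $A$ has been that of \textit{Masser},\footnote{\textit{Masser} gave a polynomial bound in Compositio Math.\ 53 (1984), p.~153, and the exponent $2g+1$ in a letter to Bertrand of 1986. For $g=1$ see Bull.\ Soc.\ Math.\ France 117 (1989), p.~247, and for an explicit version in all dimensions see \textit{Gaudron} and \textit{R\'emond}, Nombre de petits points sur une vari\'et\'e ab\'elienne, J.\ Inst.\ Math.\ Jussieu (2025).} namely $c\,D^{-(2g+1)}(\log 3D)^{-2g}$. We lower this exponent in every dimension. \textit{For every $A$ there are positive constants $c$ and $\kappa$, independent of $P$, such that}
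\begin{align}
\hh(P)&\ge c\,D^{-(2g-1)}(\log 3D)^{-\kappa} &&\text{if } g\ge2,\label{main}\\
\hh(P)&\ge c\,D^{-8/3}(\log 3D)^{-3} &&\text{if } g=1.\label{mainell}
\end{align}
For abelian surfaces the exponent thus falls from $5$ to $3$. The conjecture itself, which for simple $A$ asks for the exponent $1/g$, is not proved here.\footnote{More is known for special $A$. With complex multiplication the conjectured exponent is reached up to logarithms by \textit{Laurent} (S\'em.\ Th\'eorie des Nombres, Paris 1981--82, p.~137) and by \textit{David} and \textit{Hindry} (J.\ reine angew.\ Math.\ 529, p.~1). For elliptic curves with non-integral invariant, \textit{Hindry} and \textit{Silverman} (S\'em.\ Th\'eorie des Nombres, Paris 1988--89) have the exponent $2$ and \textit{David} (J.\ Number Theory 64, p.~104) has $15/8$. So (\ref{mainell}) is an improvement for the curves with integral invariant for which no supersingular prime is known.}

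Our tool is the determinant formed from the values of $R$ functions at $R$ points, which for elliptic functions was resolved into sigma factors by \textit{Frobenius} and \textit{Stickelberger} (J.\ reine angew.\ Math.\ 83, p.~175). We start from a general inequality for such determinants and apply it first at a complex place and then at a finite one. This bounds the number of small points whose conjugates are unevenly distributed. The decisive observation is then that the conjugates of the multiples of $P$ cannot, in mean square, be distributed more evenly than $D$ random points, and that an unevenness of order $D^{-1/2}$ is enough. The case $g=1$, where we use N\'eron functions instead, comes last.

\medskip

Enlarging $k$ does not increase $D$, and the heights attached to two symmetric ample bundles are bounded by constant multiples of each other. After a finite extension $A$ is isogenous to a product of geometrically simple varieties, and in one of these the image of $P$ has infinite order and height $O(\hh(P))$. Since $8/3<3$, we may therefore suppose that $A$ is geometrically simple and that its endomorphisms are defined over $k$. We may also suppose that $\LL$ is a fourth power, so that it embeds $A$ in some $\PP^M$ and all sections of $\LL^n$ are given by forms of degree $n$. The letters $c$, $C$, $\kappa$ denote positive constants, not always the same, which depend only on these data and on the test function $\varphi$ introduced below.

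We regard $\Qb$ as a subfield of $\CC$. Let $k'\supset k$ be a number field over which the points and sections in question are defined. The letter $v$ runs through the embeddings of $k'$ in $\CC$ and in the fields $\Qb_p$, and $\sum_v$ always denotes the sum divided by $[k':\Q]$. Once rigidified at the origin, $\LL$ carries a canonical metric for each $v$. For these metrics the isomorphism of the theorem of the cube and the isomorphisms $[m]^*\LL\simeq\LL^{m^2}$ are isometries, and
\[
n\hh(y)=-\sum_v\log\|s(y)\|_v
\]
for every section $s$ of $\LL^n$ with $s(y)\ne0$ (\textit{Bombieri} and \textit{Gubler}, Heights in Diophantine Geometry, \S\,9.5). Fix a section $s_0\neq0$ of $\LL$ over $k$ and put $c_v=\max(1,\sup\|s_0\|_v)$. Then $c_v=1$ above almost all primes, and $\sum_v\log c_v\le C$.

When $n=m^2$ is a square, the sections of $\LL^n$ over $\Qb$ have a basis whose members satisfy $\sup\|s\|_v\le c_v$ for all $v$. Indeed, the theta group of $\LL^n$ acts irreducibly on these sections (\textit{Mumford}, Invent.\ Math.\ 1, p.~287, Theorem~2), and each of its elements is a scalar multiple of one of finite order. The images of $[m]^*s_0$ under the elements of finite order therefore span, and it suffices to see that these elements preserve the metrics. Such an element is an isomorphism of a translate of $\LL^n$ with $\LL^n$. If it multiplies norms at $x$ by $e^{\nu(x)}$, the theorem of the cube gives $\nu(x+x')-\nu(x)-\nu(x')+\nu(0)=0$. Being bounded, $\nu$ is constant, and the constant is zero because the order is finite.

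Take $R$ members $s_1,\dots,s_R$ of this basis and $R$ points $y_1,\dots,y_R$ of $A(\Qb)$, and form
\[
\Delta=\det\bigl(s_i(y_j)\bigr),
\]
an element of the tensor product of the fibres of $\LL^n$ at the $y_j$. If $\Delta\ne0$, the product formula gives $\sum_v\log\|\Delta\|_v=-n\sum_j\hh(y_j)$. We have $\|\Delta\|_v\le c_v^R$ for finite $v$ and $\|\Delta\|_v\le R^{R/2}c_v^R$ for complex $v$, and $R\le Cn^g$. Hence, whenever $\Delta\neq0$, every set $\mathcal S$ of embeddings satisfies
\begin{equation}\label{gen}
-\sum_{v\in\mathcal S}\log\|\Delta\|_v\le n\sum_{j}\hh(y_j)+CR\log 2n .
\end{equation}

\medskip

In the first application of (\ref{gen}) we use the whole basis, and $\mathcal S$ consists of the complex embeddings that are the identity on $k$.\footnote{The argument is a form of the variational principle of \textit{Szpiro}, \textit{Ullmo} and \textit{Zhang} (Invent.\ Math.\ 127, p.~337). \textit{Yap} (arXiv:2410.21679) made that principle quantitative by means of Bergman kernels, with an exceptional hypersurface of degree $O(\varepsilon^{-8})$; we need the exponent $2$. Differentiating the Gram determinant is familiar from the theory of Fekete points (\textit{Berman}, \textit{Boucksom} and \textit{Witt Nystr\"om}, Acta Math.\ 207, p.~1).} Let $\varphi$ be a smooth real function on $A(\CC)$ with integral zero, and let $\langle\varphi\rangle(y)$ be its mean over the conjugates of $y$ over $k$.

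Write $A(\CC)$ as a quotient of $\CC^g$, in coordinates for which the hermitian form of $\LL$ is $|z|^2$. The sections of $\LL^n$ become entire functions $f$ with $\|f\|^2=|f|^2e^{-\pi n|z|^2}$, and $R$ is $n^g$ times the Lebesgue volume of $A(\CC)$. For $0\le t\le1$ put
\[
\psi(z)=\pi|z|^2-2t\varphi(z),\qquad I_t(f)=\int_{A(\CC)}|f|^2e^{-n\psi}.
\]
If $f_1,\dots,f_R$ are orthonormal for $I_t$, the function
\[
B_t(z)=\sum_i|f_i(z)|^2e^{-n\psi(z)}=\max_{f\neq0}\frac{|f(z)|^2e^{-n\psi(z)}}{I_t(f)}
\]
has integral $R$. By Taylor's formula $\psi(z+w)\le\psi(z)+2\operatorname{Re}\ell(w)+\pi(1+Ct)|w|^2$, with a complex linear form $\ell$ depending on $z$. Let the ball $|w|<r_0$ inject into $A(\CC)$. The mean value inequality for $|f(z+w)e^{-n\ell(w)}|^2$ on spheres gives
\[
I_t(f)\ge|f(z)|^2e^{-n\psi(z)}\int_{|w|<r_0}e^{-\pi n(1+Ct)|w|^2}\,dw .
\]
Over all of $\CC^g$ the last integral would be $n^{-g}(1+Ct)^{-g}$, and the ball carries at least the fraction $(1+C/n)^{-1}$ of this. Hence $B_t\le n^g(1+\theta)$ with $\theta=C(t+1/n)$. The function $n^g(1+\theta)-B_t$ is thus non-negative with integral $\theta R$. As $\varphi$ has integral zero, it follows that
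\[
\Bigl|\int\varphi B_t\Bigr|\le\theta R\max|\varphi| .
\]

Now let $v\in\mathcal S$, and let $\Gamma(t)$ be the Gram determinant of the sections $v(s_i)$ for $I_t$. Its logarithmic derivative is $2n\int\varphi B_t$, and $\Gamma(0)\le C^R$. Therefore $\log\Gamma(t)\le CR(nt^2+1)$. Passing to the basis $f_i$ and using Hadamard's inequality, we get
\[
\|\Delta\|_v^2\prod_je^{2nt\varphi(vy_j)}\le\Gamma(t)\prod_jB_t(vy_j),
\]
and so
\[
\log\|\Delta\|_v\le-nt\sum_j\varphi(vy_j)+CR(nt^2+\log2n).
\]
Since $\sum_{v\in\mathcal S}\varphi(vy)=\langle\varphi\rangle(y)/[k:\Q]$, inequality (\ref{gen}) shows that $\Delta\ne0$ implies
\[
nt\sum_j\langle\varphi\rangle(y_j)\le C_1\Bigl(n\sum_j\hh(y_j)+Rnt^2+R\log2n\Bigr)
\]
with a constant $C_1\ge1$.

Let $0<\varepsilon\le1$, and suppose that all the $y_j$ satisfy $\langle\varphi\rangle(y)\ge\varepsilon$ and $\hh(y)\le\varepsilon^2/(8C_1^2)$. With $t=\varepsilon/(2C_1)$ the last inequality gives $n\varepsilon^2\le8C_1^2\log2n$, which is false for a suitable square $n\le C\varepsilon^{-2}\log(3/\varepsilon)$. For this $n$ the determinant vanishes however the $y_j$ are chosen among such points, so that one non-zero section vanishes at all of them. They form a Galois-stable set, so the section may be taken over $k$. We have proved:
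\stmt{hyp}{The points $y\in A(\Qb)$ with $\langle\varphi\rangle(y)\ge\varepsilon$ and $\hh(y)\le c\,\varepsilon^2$ are zeros of a non-zero section of $\LL^n$ over $k$, where $n\le C\varepsilon^{-2}\log(3/\varepsilon)$.}

\medskip

To count the small zeros of a section we shall apply (\ref{gen}) at a finite place.\footnote{The corresponding count in tori is due to \textit{Amoroso} and \textit{Viada} (Duke Math.\ J.\ 150, p.~407), from whom we take the comparison of Hilbert functions and the final induction. On abelian varieties, lower bounds of similar strength for the essential minimum were proved by \textit{Galateau} (Comment.\ Math.\ Helv.\ 85, p.~775) under a conjecture on ordinary primes. The Verschiebung allows us to do without that conjecture.} This requires two estimates for Hilbert functions. Let $W\subset A$ be reduced and of pure dimension $d$, and let $H(W,L)$ be the number of forms of degree $L$ that are linearly independent on $W$. Then
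\begin{equation}\label{upper}
H(W,L)\le\binom{L+d}{d}\deg W
\end{equation}
(\textit{Chardin}, Bull.\ Soc.\ Math.\ France 117, p.~305). If moreover $W$ is a union of irreducible components of a set $Z$ cut out in $\PP^M$ by forms of degree at most $\delta$, then
\begin{equation}\label{lower}
H(W,L)\ge\binom{L-M\delta+d}{d}\deg W\qquad(L\ge M\delta).
\end{equation}
This is due to \textit{Chardin} and \textit{Philippon} (J.\ Algebraic Geom.\ 8, p.~471), and can be verified as follows. A general linear space $\Pi$, given by $\ell_1=\dots=\ell_d=0$, meets $W$ transversally in $\deg W$ points $x_a$, which are isolated in $Z\cap\Pi$. Let $\mathfrak a$ be the ideal sheaf generated on $\Pi$ by the given forms. The multiplier ideal $\mathcal J$ of $\mathfrak a^{M-d}$ has zero set $Z\cap\Pi$, because $M-d=\dim\Pi$. By Nadel's theorem, $H^1(\Pi,\mathcal J\otimes K_\Pi(l))=0$ for $l>(M-d)\delta$ (\textit{Lazarsfeld}, Positivity in Algebraic Geometry II, \S\,9.4). In particular $H^1(\Pi,\mathcal J(M\delta))=0$, so there are forms $u_a$ of degree $M\delta$ with $u_a(x_b)\ne0$ exactly when $a=b$. Choose a linear form $\ell_0$ vanishing at no $x_a$. Suppose that $\sum_au_aQ_a(\ell_0,\dots,\ell_d)$ vanishes on $W$, with forms $Q_a$ of degree $L-M\delta$ that are not all zero. Put $\ell_0=1$ and let $Q_b$ have the least order at the origin. At $x_b$ the functions $\ell_1,\dots,\ell_d$ are local coordinates on $W$, and $u_bQ_b$ has smaller order than every other term. This contradiction proves (\ref{lower}).

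Now let $\delta$ be an integer exceeding a large constant $\delta_0$. Let $Z\subset A$ be cut out in $\PP^M$ by forms over $k$ of degree at most $\delta$, and let $V$ be a $k$-irreducible component of $Z$ of dimension $d$, where $0<d<g$. Its geometric components are the conjugates of one of them, $V_1$, and $\deg V\le\delta^M$ by B\'ezout's theorem. Put $T=\lceil\log\delta\rceil$.

Call a prime $p$ exceptional if $V_1+\xi$ is a component of $V$ for some $\xi$ of order $p$. There are at most $CT$ such primes, by an argument that goes back to \textit{Dobrowolski} (Acta Arith.\ 34, p.~391). First, the stabiliser $\bigcap_{x\in V_1}(V_1-x)$ is finite because $A$ is simple. It is cut out by forms of degree at most $\deg V$, so its order is at most $(\deg V)^M$ and has at most $CT$ prime factors. Secondly, let $p_1,\dots,p_s$ be the other exceptional primes, so that $\sigma_iV_1=V_1+\xi_i\ne V_1$ with $\sigma_i\in\operatorname{Gal}(\Qb/k)$ and $\xi_i$ of order $p_i$. Let $\mathfrak G_i$ be the group of those $\sigma$ for which $\sigma V_1$ is a translate of $V_1$ by a point killed by $p_1\cdots p_i$. If $\sigma_i$ lay in $\mathfrak G_{i-1}$, then $V_1$ would be stabilised by some $\xi_i-\xi'$ with $\xi'$ of order prime to $p_i$, and hence by its multiple $\xi_i$. So these groups increase strictly, and $2^s$ is at most the index of $\mathfrak G_0$, which is at most $\deg V$.

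By Chebotarev's theorem we can therefore choose a prime $p$ which splits completely in $k$, is not exceptional, and satisfies
\[
T^{M+2}\le p\le2T^{M+2}.
\]
Multiplication by $p$ is then generically injective on $V$, so that $W=[p]V$ has degree $p^{2d}\deg V$.

We claim that (\ref{lower}) applies to $W$ with $p^{2g}\delta$ in place of $\delta$. Let $f$ run through the sections of $[p]^*\LL^\delta\simeq\LL^{p^2\delta}$ that vanish on $Z$. The values of $f$ at the $p^{2g}$ preimages of a point $x\in A$ lie in the fibre of $\LL^\delta$ at $x$, and their $j$-th elementary symmetric function is a section of $\LL^{j\delta}$. Let $m$ be the number of preimages in $Z$ of a general point of $W$; it is the same on all geometric components, since these are conjugate. The symmetric functions with $j>p^{2g}-m$, taken for all $f$, cut out on $A$ the set $Z'\supset W$ of points with at least $m$ preimages in $Z$. Let $y$ be a general point of $V_1$. Exactly $m$ points of $y+A[p]$ lie in $Z$, and $y$ is one of them. When $y$ moves slightly in $A(\CC)$, the other translates stay outside $Z$, so $[p]y$ can remain in $Z'$ only if $y$ remains in $Z$, that is, in $V_1$. As $[p]$ is a local isomorphism, $[p]V_1$ is a component of $Z'$. This proves the claim.

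Take a square $L$ with $2Mp^{2g}\delta\le L\le8Mp^{2g}\delta$, and put
\[
R=H(W,L),\qquad\rho=T^{M+1}H(V,pL).
\]
By (\ref{upper}) and (\ref{lower}),
\begin{equation}\label{half}
\frac\rho R\le T^{M+1}\,\frac{(2p)^d}{p^{2d}}\le\frac2T\le\frac12 .
\end{equation}
From our basis of sections of $\LL^L$ choose $s_1,\dots,s_R$ linearly independent on $W$. For points $y_1,\dots,y_R$ of $V(\Qb)$ we consider
\[
\Delta=\det\bigl(s_i([p]y_j)\bigr),
\]
and show that it is divisible by a high power of $p$.

Fix an embedding $k\subset\Q_p$, and let $\mathcal S$ be the set of the $v$ extending it. Since $p$ is large, the closure of $A$ in $\PP^M$ over $\Z_p$ is an abelian scheme, it defines the canonical metric, and $c_v=1$. For the same reason its ring of sections is generated in degree one. Thus the sections of norm at most $1$, and among them the $s_i$, are given by forms with integral coefficients.

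On the reduction of $A$, which is defined over $\mathbb F_p$, we have $[p]=\mathrm{Ver}\circ\mathrm{Fr}$, where the Frobenius $\mathrm{Fr}$ raises the coordinates to the $p$-th power. The bundle $\mathcal N=\mathrm{Ver}^*\LL\otimes\LL^{-p}$ is symmetric, and $\mathcal N^p=\mathrm{Fr}^*\mathcal N$ is trivial. A torsion bundle is antisymmetric, so $\mathcal N^2$ is trivial as well, and hence so is $\mathcal N$. The Verschiebung $\mathrm{Ver}$ is therefore given everywhere by the reductions of forms $G=(G_0,\dots,G_M)$ of degree $p$ over $\Z_p$. Let $O$ be the ring of integers of a finite extension of $\Q_p$, and let $x\in O^{M+1}$ be a primitive coordinate vector of a point $y$ of $A$. Then $[p]y$ has a primitive coordinate vector
\[
x'\equiv G(x^p)\equiv G(x)^p\pmod{pO},
\]
the powers being taken coordinatewise.

For a form $F$ of degree $L$ over $\Z_p$ write $F_\alpha=\partial^\alpha F/\alpha!$. Let $\mathfrak F$ be the module of those $F$ for which all the forms $F_\alpha\circ G$ with $|\alpha|<T$ vanish on $V$. These are at most $\rho$ linear conditions over $\Q_p$. Hence the forms of degree $L$ over $\Z_p$ have a basis of which all but at most $\rho$ members lie in $\mathfrak F$. For $F\in\mathfrak F$ and $y\in V$ we have
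\begin{equation}\label{cong}
F(x')\equiv0\pmod{p^TO}.
\end{equation}
To see this we use a device of \textit{Amoroso} and \textit{David} (J.\ reine angew.\ Math.\ 513, p.~145). The ring $O$ has the form $\Z_p[\beta]$ (\textit{Serre}, Local Fields, III, \S\,6). Let $\mu(\tau)$ be the minimal polynomial of $\beta$, and write $G(x)=a(\beta)$ with a vector $a(\tau)$ of polynomials over $\Z_p$. For $|\alpha|<T$ the polynomial $F_\alpha(a(\tau))$ vanishes at $\beta$ to order at least $T-|\alpha|$, and so is divisible by $\mu^{T-|\alpha|}$ in $\Z_p[\tau]$. Modulo $p$ we have $\mu(\beta^p)\equiv\mu(\beta)^p=0$ and $a(\beta^p)\equiv a(\beta)^p\equiv x'$. Every term of the expansion
\[
F(x')=\sum_\alpha F_\alpha\bigl(a(\beta^p)\bigr)\,\bigl(x'-a(\beta^p)\bigr)^\alpha
\]
is therefore divisible by $p^T$, which is (\ref{cong}).

If the $s_i$ are expressed in the basis just described, $\Delta$ becomes an integral combination of determinants in each of which at least $R-\rho$ rows are divisible by $p^T$. By (\ref{half}) we obtain $\|\Delta\|_v\le p^{-TR/2}$ for all $v\in\mathcal S$. If $\Delta\ne0$ and all the $y_j$ have height at most $1/(p^2L)$, then (\ref{gen}) gives
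\[
\frac{T\log p}{2[k:\Q]}\le1+C\log2L\le CT ,
\]
which is false when $\delta_0$, and with it $p$, is large enough. So all these determinants vanish, and a non-trivial combination $s$ of the $s_i$ vanishes at $[p]y$ for every $y\in V$ of height at most $1/(p^2L)$. The section $[p]^*s$ is given by a form of degree $p^2L$ that vanishes at these points but not identically on $V$. As the points form a Galois-stable set, there is such a form over $k$. Finally $p^2L\le\delta^+$, where $\delta^+=\delta\lceil\log\delta\rceil^{\kappa}$ with a suitable constant integer $\kappa$. Thus:
\stmt{cut}{There is a form over $k$ of degree at most $\delta^+$ which vanishes at all points of $V$ of height at most $1/\delta^+$, but not identically on $V$.}

Let now $Z_1\subset A$ be the zero set of a non-zero section of $\LL^n$ over $k$. Put $\delta_1=n+\lceil\delta_0\rceil$ and $\delta_{i+1}=\delta_i^+$, so that $\delta_g\le Cn(\log3n)^\kappa$, and call a point small if its height is at most $1/\delta_g$. For \textit{every} $k$-irreducible $V_0\subset Z_1$ of positive dimension, some form over $k$ of degree at most $\delta_g$ vanishes at the small points of $V_0$ but not on $V_0$. For suppose that there is none. Assume that, for some $i<g$, we have a set $Z_i$ with $V_0\subset Z_i\subset A$, cut out over $k$ in degree at most $\delta_i$, whose $k$-irreducible components containing $V_0$ have dimension at most $g-i$. This holds for $i=1$. For each of these components (\ref{cut}) furnishes a form, which vanishes at the small points of $V_0$ and hence on $V_0$. Adjoining all these forms to the equations of $Z_i$, we obtain a set $Z_{i+1}$ with the same properties for $i+1$. The existence of $Z_g$ contradicts $\dim V_0>0$.

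We may therefore cut each component of $Z_1$ by such a form, then each component of the intersections, and so on. No small point is lost, and each step lowers the dimension by one and multiplies the total degree by at most $\delta_g$. After $g-1$ steps we see that $Z_1$ has at most $n\,\delta_g^{\,g-1}\deg A$ small points. Together with (\ref{hyp}) this bounds the number of points with $\langle\varphi\rangle(y)\geq\varepsilon$ and sufficiently small height. Fix a non-trivial character $\chi$ of the compact group $A(\CC)$, and take for $\varphi$ the four functions $\pm\operatorname{Re}\chi$, $\pm\operatorname{Im}\chi$, with $\varepsilon/2$ in place of $\varepsilon$. For $0<\varepsilon\le1$ we find:
\stmt{count}{At most $C\varepsilon^{-2g}\bigl(\log(3/\varepsilon)\bigr)^{\kappa}$ points $y\in A(\Qb)$ satisfy both $|\langle\chi\rangle(y)|\ge\varepsilon$ and $\hh(y)\le c\,\varepsilon^2\bigl(\log(3/\varepsilon)\bigr)^{-\kappa}$.}

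\medskip

We return to the point $P$ and suppose that $g\ge2$. Let $\alpha_1,\dots,\alpha_r$ be linearly independent endomorphisms of $A$, where $1\le r\le2g-2$; one may always take $r=1$ and $\alpha_1=1$. Assume at first that no two of the conjugates $P_1,\dots,P_D$ of $P$ differ by a torsion point. Every endomorphism $\alpha\ne0$ is an isogeny, so $\alpha P$ then has exactly $D$ conjugates.

Only a bounded number of $\alpha\neq0$ give the same set of conjugates. Indeed, let $\Omega$ be the set of those $\gamma$ in the division algebra $\operatorname{End}(A)\otimes\Q$ for which $\gamma P$ is conjugate to $P$ in $A(\Qb)\otimes\Q$. It is finite and closed under multiplication, and so is a finite subgroup of $\mathrm{GL}_{2g}(\Q)$. By Minkowski's theorem its order is bounded in terms of $g$. If $\alpha P$ and $\alpha'P$ are conjugate, then $\alpha^{-1}\alpha'\in\Omega$.

Let $N$ be a positive integer. For $\alpha=n_1\alpha_1+\dots+n_r\alpha_r$ with $|n_i|<N$ put $w_\alpha=\prod_i(1-|n_i|/N)$, so that $\sum w_\alpha=N^r$. The Fej\'er kernel\footnote{Its use in Lehmer's problem goes back to \textit{Blanksby} and \textit{Montgomery} (Acta Arith.\ 18, p.~355) and, for elliptic curves, to \textit{Zhang} and to \textit{Hindry} and \textit{Silverman}, l.~c. The mean square inequality (\ref{fejer}) is classical in the theory of power sums.} $K_N(\zeta)=\sum_{|n|<N}(1-|n|/N)\zeta^n$ is non-negative on the unit circle, and $K_N(1)=N$. Keeping only the terms with $a=b$, we find
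\begin{equation}\label{fejer}
\sum_\alpha w_\alpha\,\bigl|\langle\chi\rangle(\alpha P)\bigr|^2=\frac1{D^2}\sum_{a,b=1}^D\prod_{i=1}^rK_N\bigl(\chi(\alpha_iP_a-\alpha_iP_b)\bigr)\ge\frac{N^r}D .
\end{equation}

Suppose now that
\begin{equation}\label{supp}
N^2\,\hh(P)\le c_1D^{-1}(\log3D)^{-\kappa},
\end{equation}
with the $\kappa$ of (\ref{count}) and a sufficiently small constant $c_1$. Since $\hh(\alpha P)\le CN^2\hh(P)$, the points $\alpha P$ and their conjugates satisfy the height condition of (\ref{count}) whenever $(8D)^{-1/2}\le\varepsilon\le1$. For such $\varepsilon$, the number of $\alpha\ne0$ with $|\langle\chi\rangle(\alpha P)|\ge\varepsilon$ is therefore at most $CD^{-1}\varepsilon^{-2g}(\log3D)^\kappa$. On the left of (\ref{fejer}), the term $\alpha=0$ equals $1$, and the terms with $|\langle\chi\rangle(\alpha P)|^2<1/(2D)$ contribute at most $N^r/(2D)$. Each remaining term has $\varepsilon\le|\langle\chi\rangle(\alpha P)|<2\varepsilon$ for some $\varepsilon=2^{-j}$ in the above range. Consequently
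\[
\frac{N^r}{2D}\le1+\frac{C(\log3D)^\kappa}D\sum_\varepsilon\varepsilon^{2-2g},
\]
and, as $g\ge2$,
\[
N^r\le CD^{g-1}(\log3D)^\kappa .
\]
For the least $N$ that violates this inequality, (\ref{supp}) must be false. With new values of $c$ and $\kappa$ we conclude that
\begin{equation}\label{endo}
\hh(P)\ge c\,D^{-1-2(g-1)/r}(\log3D)^{-\kappa}.
\end{equation}

It remains to remove the assumption on the conjugates. If exactly $m$ of them are congruent to $P$ modulo torsion, their sum $Q$ differs from $mP$ by a torsion point. The point $Q$ is fixed by every automorphism over $k$ that fixes $P$ modulo torsion. It therefore has $D/m$ conjugates, no two of which differ by a torsion point, and $\hh(Q)=m^2\hh(P)$. Since $1+2(g-1)/r\ge2$, inequality (\ref{endo}) for $Q$ implies it for $P$.

Thus (\ref{endo}) holds for all points of infinite order on a simple abelian variety of dimension $g\ge2$. For $r=1$ it is (\ref{main}). With real multiplication one may take $r=g$, and the exponent becomes $3-2/g$.

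\medskip

For $g=1$ the sum over $\varepsilon$ no longer dominates the term $\alpha=0$, and the argument gives only the exponent $3$. Here, however, the height of each difference of two points can be treated separately. This gives a whole matrix of inequalities in place of the single inequality (\ref{gen}). For comparison, the determinant of a full basis is by the formula of \textit{Frobenius} and \textit{Stickelberger} (l.~c., formula~(3)) a constant multiple of
\[
\frac{\sigma(u_1+\dots+u_n)\prod_{i<j}\sigma(u_i-u_j)}{\prod_i\sigma(u_i)^n},
\]
which likewise has one factor $\sigma(u_i-u_j)$ for each difference. The local contributions to the height are the N\'eron functions $\lambda_v$. If $\hh$ now denotes the height attached to the divisor $(0)$, then
\[
\hh(y)=\sum_v\lambda_v(y)\qquad(y\ne0).
\]
We use the following properties (\textit{Silverman}, Advanced Topics in the Arithmetic of Elliptic Curves, Ch.~VI). At a finite place of potentially good reduction $\lambda_v\ge0$, and we put $\lambda_v^*=0$. At any other finite place
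\[
\lambda_v(y)\ge\lambda_v^*(y):=\log|j(A)|_v\sum_{m\ne0}\frac{e^{2\pi im\,\omega(y)}}{4\pi^2m^2},
\]
where $|j(A)|_v>1$ and $\omega$ is the homomorphism to $\mathbb R/\Z$ given by the valuation in Tate's uniformisation. At a complex place $\lambda_v$ has integral zero and equals $-\log|z|+O(1)$ near the origin, and its Laplacian is a positive constant minus $2\pi$ times the unit mass at the origin. Its Fourier coefficients at the non-trivial characters are therefore positive.

At the complex places we smooth $\lambda_v$, following an idea of \textit{Elkies} (\textit{Lang}, Introduction to Arakelov Theory, VI, \S\,5). Let $\lambda_v^*$ be obtained by averaging $\lambda_v$ twice over discs of small radius $\varepsilon$. This multiplies each Fourier coefficient by the square of a real number, which tends to $1$ as $\varepsilon\to0$. The function $\lambda_v^*$ is continuous and $\lambda_v^*(0)\le\log(1/\varepsilon)+C$. Since the Laplacian of $\lambda_v$ is bounded above, we also have $\lambda_v^*\le\lambda_v+C\varepsilon^2$. Fix a non-trivial character $\chi_v$ on each of the finitely many complex curves obtained from $A$ by embedding $k$ in $\CC$. There is a constant $c_2>0$ such that $\lambda_v^*-c_2\operatorname{Re}\chi_v$ is positive definite for all small $\varepsilon$.

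Let $k'$ be an extension of $k$ of degree $D$, and put $\eta=c_3D^{-2/3}$, where $c_3$ will be fixed presently. Let $y_1,\dots,y_N$ be distinct points of $A(k')$ of height at most $\eta/8$, so that their differences have height at most $\eta/2$. We form the real symmetric matrices
\[
S=\Bigl(\sum_v\lambda_v^*(y_i-y_j)\Bigr),\qquad U=\Bigl(\sum_{v\text{ complex}}\operatorname{Re}\chi_v(y_i-y_j)\Bigr).
\]
Both $U$ and $S-c_2U$ are positive semidefinite, so each eigenvalue of $S$ is at least the corresponding eigenvalue of $c_2U$. Moreover $U$ has trace $N$ and rank at most $2[k':\Q]$. By convexity the eigenvalues $\gamma_1\ge\dots\ge\gamma_N\ge0$ of $S$ satisfy
\begin{equation}\label{cubelow}
\sum_i\gamma_i^3\ge c_4\frac{N^3}{D^2},\qquad c_4=\frac{c_2^3}{4[k:\Q]^2}.
\end{equation}
We define $c_3$ by $128c_3^3=c_4$, and take $\varepsilon=c/D$ so small that the error $C\varepsilon^2$ above is at most $\eta/2$. The entries of $S$ off the diagonal are then at most $\eta$, and those on the diagonal have a common value $\Lambda\le C\log3D$.

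Let $J$ be the matrix whose entries are all $1$. The matrix $Y=\Lambda I-S+\eta J$ has no negative entry, and so the trace of $Y^3$ is not negative.\footnote{This use of the cube is a familiar device of spectral graph theory. The argument was suggested by the theory of spherical codes, where the same exponent $2/3$ occurs; see \textit{Balla}, Small codes, arXiv:2305.19047.} The largest eigenvalue of $Y$ is at most $\Lambda+\eta N$. Since $J$ has rank one, interlacing shows that the others are at most $\Lambda-\gamma_2,\dots,\Lambda-\gamma_N$ respectively. Hence
\[
0\le(\Lambda+\eta N)^3+\sum_{i\ge2}(\Lambda-\gamma_i)^3 .
\]
By the Perron--Frobenius theorem no eigenvalue of $Y$ is below $-(\Lambda+\eta N)$, so that $\gamma_1\le2(\Lambda+\eta N)$. For every $\gamma\ge0$ we have $(\Lambda-\gamma)^3\le2\Lambda^3-\gamma^3/8$, as one sees by separating the cases $\gamma\le2\Lambda$ and $\gamma>2\Lambda$. These three inequalities give
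\[
\sum_i\gamma_i^3\le16(\Lambda+\eta N)^3+16N\Lambda^3\le64\eta^3N^3+80N\Lambda^3 .
\]
The term $64\eta^3N^3$ is half the lower bound in (\ref{cubelow}), and therefore $c_4N^2\le160D^2\Lambda^3$. \textit{Masser}'s count of small points (l.~c.) reaches to the height $c/D$. For every elliptic curve $A$ over $k$ we have now shown:
\stmt{ellcount}{If $[k':k]=D$, then $A(k')$ has at most $CD(\log3D)^{3/2}$ points of height at most $c\,D^{-2/3}$.}
Take $k'=k(P)$, and let $N$ be the least integer exceeding this bound. One of the points $P,2P,\dots,NP$ then has height greater than $c\,D^{-2/3}$, whence
\[
\hh(P)\ge c\,D^{-8/3}(\log3D)^{-3}.
\]
This is (\ref{mainell}). By the reduction to simple factors made at the outset, it also completes the proof of (\ref{main}) for all abelian varieties.

\end{document}
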